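# Analyticity of the $L^q$-spectrum under the weak separation condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feng and Wu proved that the $L^q$-spectrum of a finite type self-similar measure with commensurable ratios is differentiable on $(0,\infty)$. We prove that it is real analytic on an open interval containing $[0,\infty)$, and we do so for every self-similar or self-conformal measure on $\mathbb R^d$ with the weak separation condition. On this interval the spectrum is affine or has strictly negative second derivative everywhere. We also treat homogeneous algebraic self-similar measures on $\mathbb R$ whose ratio has no conjugate on the unit circle. With no separation assumption, their spectrum is analytic on $(0,\infty)$ except at one point at most.

## 1. Results

For a compactly supported probability measure $\mu$ on $\mathbb R^d$, put
$$\Theta(q,\delta)=\sup\sum_i\mu(B(x_i,\delta))^q,\qquad \tau(q)=\liminf_{\delta\to0}\frac{\log\Theta(q,\delta)}{\log\delta}.$$
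The supremum is over families of disjoint closed balls centred in $\operatorname{supp}\mu$. The function $\tau$ is concave and $\tau(1)=0$.

### Previous work

Under the open set condition, $\tau$ is analytic for self-similar and self-conformal measures [CM, P]. With overlaps, the best results known to me are the following.

- Feng [F03] proved differentiability on $(0,\infty)$ for equicontractive finite type systems on $\mathbb R$. Wu [W] extended this to $\mathbb R^d$ and to commensurable ratios.
- Differentiability is known for special classes with incommensurable ratios [DN, NX, R, X]. Explicit formulas, in some cases giving analyticity, are known for multinacci Bernoulli convolutions and certain Cantor convolutions [LN98, F05, LW].
- Under the weak separation condition of Lau and Ngai [LN99], Feng and Lau [FL] proved the multifractal formalism for $q\ge0$, without excluding phase transitions.
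- Hautecœur [H], extending work of Guivarc'h and Le Page, proved analyticity of the matrix pressure for $q>0$. He assumes proximality and the absence of common invariant subspaces. For the matrices in [F03, W], what is established is the irreducibility of their sum.
- For homogeneous algebraic systems on $\mathbb R$, Shmerkin [Sh] expressed $\tau$ on $[1,\infty)$ as a limit. When there are no exact overlaps, this limit is explicit, and Barral and Feng [BF] computed $\tau$ on $[0,1]$.

### Setting

Let $m\ge2$, let $\Sigma=\{1,\dots,m\}^{\mathbb N}$ with shift $\sigma$, and let $(p_1,\dots,p_m)$ be a positive probability vector. For a word $I=i_1\dots i_n$ write $|I|=n$, $p_I=p_{i_1}\cdots p_{i_n}$ and $S_I=S_{i_1}\cdots S_{i_n}$. For a Hölder function $\psi:\Sigma\to(0,\infty)$ put
$$\psi_I(\omega)=\sum_{0\le j<|I|}\psi(\sigma^j(I\omega)).$$

A *conformal system* consists of a compact set $K\subset\mathbb R^d$, normalised to have diameter $1$, and maps $S_i:K\to K$ with $K=\bigcup S_iK$, such that for some such $\psi$
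$$|S_Ix-S_Iy|\asymp e^{-\psi_I(\omega)}|x-y|\tag{1}$$
uniformly in $I$, $\omega$ and $x,y\in K$. This covers every IFS of similitudes whose attractor is not a point. By the standard distortion estimates [P], it also covers $C^{1+\gamma}$ conformal IFSs. The associated probability measure is given by $\mu=\sum p_i\,\mu\circ S_i^{-1}$.

Let $G$ be the monoid of the maps $S_I:K\to K$. The *weak separation condition* (WSC) says that for every $C$,
$$\sup_{x,\delta}\#\{g\in G:\ \delta/C\le\operatorname{diam}gK\le C\delta,\ gK\cap B(x,\delta)\ne\emptyset\}<\infty .$$
The usual formulation with stopping words implies this one, because each map counted here is a stopping map at a comparable scale followed by a word of bounded length. Finite type systems satisfy the WSC [Ng].

**Theorem A.** *Let $\mu$ be the measure of a conformal system with the WSC. There is $q_0<0$ such that the following hold.*

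1. *$\tau$ is real analytic on $(q_0,\infty)$.*
2. *Let $s=-\tau(0)$, the box dimension of $K$. If $\sup_{x,\delta}\delta^{-s}\mu(B(x,\delta))<\infty$, then $\tau(q)=s(q-1)$ on $(q_0,\infty)$. Otherwise $\tau''(q)<0$ for every $q>q_0$.*

Compared with [W], differentiability is replaced by analyticity and the range extends past $0$. Finite type is weakened to the WSC, and neither commensurability nor linearity of the maps is assumed.

For self-similar measures with the WSC, [FL] shows that the set of points of local dimension $\tau'(q)$, $q>0$, has Hausdorff dimension $q\tau'(q)-\tau(q)$. So Theorem A also shows that the multifractal spectrum is real analytic on $(\tau'(\infty),\tau'(0))$.

**Theorem B.** *Let $S_i(x)=\lambda x+t_i$ on $\mathbb R$, where $\lambda\in(0,1)$ and the distinct numbers $t_i$ are algebraic. Suppose that no Galois conjugate of $\lambda$ has modulus $1$. Then there is $q_1\in[0,\infty]$ such that $\tau$ is affine on $(0,q_1)$ and real analytic on $(q_1,\infty)$.*

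The new case of Theorem B is that of exact overlaps. An example is the Bernoulli convolution for which $1/\lambda$ is the positive root of $x^4-x-1$, which is not a Pisot number.

**Sharpness.** The number $q_0$ cannot be chosen uniformly. Take $S_j(x)=(x+j)/2$ and $p_j=2^{-k}\binom kj$ for $0\le j\le k$, with $k\ge2$. Then $\mu$ is the $k$-fold convolution of Lebesgue measure on $[0,1]$, so $\tau(q)=q-1$ for $q\ge0$. But $\mu([0,\delta])=\delta^k/k!$ gives $\tau(q)\le kq$. Hence $q_0\ge-1/(k-1)$.

The exceptional point in Theorem B can occur, so the WSC cannot be dropped from Theorem A. For $\lambda=2/3$, translations $0,1$ and weights $(0.7,0.3)$, formula (13) below has a corner.

### The underlying theorem

Let $G$ be any left-cancellative monoid generated by $S_1,\dots,S_m$, with a function $L:G\to[0,\infty)$ satisfying two conditions.

- **(H1)** For some Hölder $\psi>0$, the difference $L(S_I)-\psi_I(\omega)$ is bounded uniformly in $I$ and $\omega$.
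- **(H2)** For every $C$, $\ \sup_g\#\{h:\ gG\cap hG\neq\emptyset,\ |L(h)-L(g)|\le C\}<\infty$.

Define
$$W(g)=\sum_{S_I=g}p_I,\qquad P(q,t)=\sum_{g\in G}W(g)^qe^{tL(g)},\qquad T(q)=\sup\{t:P(q,t)<\infty\}.$$

**Theorem C.** *Under (H1) and (H2), $T$ is real analytic on $(q_0,\infty)$ for some $q_0<0$. On this interval, either $T$ is affine or $T''<0$ everywhere.*

The proof constructs a word $w$ at which $W$ factorises up to constants (§3). It then shows that words with few occurrences of $w$ are exponentially negligible (§4), and induces on the occurrences of $w$ (§5).

Several ideas are borrowed. Maximal neighbourhoods come from Schief [Sc] and Feng–Lau [FL], and matrix products for overlaps from Lalley [La] and Feng [F03]. The insertion argument in §4 is modelled on growth tightness arguments for groups. The spectral arguments in §5 are classical Ruelle–Perron–Frobenius theory.

## 2. Preliminaries

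In §§2–5 we assume (H1) and (H2). A word stands for its image in $G$ when it is multiplied by an element of $G$ or is the argument of a function on $G$. Implicit constants may depend on the system and on $q,t$. They never depend on variable words, elements or scales.

By (H1), $1+L(I)\asymp1+|I|$, and there is an integer $c\ge1$ with
$$|L(gh)-L(g)-L(h)|\le c,\qquad L(S_i)\le c.$$
No nonempty word represents the identity, since $L$ is unbounded on its powers. By cancellation, no word representing $g$ is a proper prefix of another such word. Therefore
$$p_I\le W(I)\le1,\qquad W(gh)\ge W(g)W(h).$$
We can write $P$ as a sum over words:
$$P(q,t)=\sum_I\varphi_{q,t}(I),\qquad \varphi_{q,t}(I)=p_I\,W(I)^{q-1}e^{tL(I)}.$$
It follows that $T$ is finite and $T(1)=0$. By Hölder's inequality, $T$ is concave.

Taking the shortest prefix with $L\ge r$ shows:
$$\text{if }0\le r\le L(I),\text{ then }I\text{ has a prefix }I'\text{ with }r\le L(I')\le r+2c.\tag{2}$$

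Put $R=6c$ and define the *layers* $G_n=\{g:|L(g)-n|\le R\}$ for $n\ge0$. Each element lies in at least one layer and in boundedly many. By (H2), an element has boundedly many left divisors with $L$ in any interval of a given length. Let $m_0$ bound the number of its left divisors in one layer.

Fix $q\geq0$. For $\chi:G\to[0,1]$ set
$$Z_n(\chi)=e^{nT(q)}\sum_{g\in G_n}W(g)^q\chi(g).$$

**Lemma 1.**

(a) *$Z_n(1)\le m_0e^{(R+c)|T(q)|}$.*

(b) *For $n,k\ge R$,*
$$Z_{n+k}(\chi)\le m_0^q\,e^{(n+k)T(q)}\sum_{g\in G_n,\,h\in G_k}W(g)^qW(h)^q\chi(gh).$$

(c) *Suppose $\chi(gh)\le\chi(g)\chi(h)$ for all $g,h$. Then either $Z_n(\chi)\ge m_0^{-q}$ for all $n\ge R$, or $Z_n(\chi)\to0$ exponentially. Moreover, $Z_n(1)\asymp1$.*

*Proof.* (a) By cancellation, an element has at most $m_0^k$ factorisations into $k$ elements of $G_n$. So for all $k$,
$$P(q,t)\ge\Big(m_0^{-1}e^{tn-|t|(R+c)}\sum_{g\in G_n}W(g)^q\Big)^k .$$
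For $t<T(q)$ the bracket is therefore at most $1$. Let $t\uparrow T(q)$.

(b) Suppose $L(I)=n+k+x$ with $|x|\le R$. Applying (2) with $r=n+x/2$ gives $I=I'I''$ with $S_{I'}\in G_n$ and $S_{I''}\in G_k$. So each $y\in G_{n+k}$ satisfies $W(y)\le\sum W(g)W(h)$, summed over the factorisations $y=gh$ with $g\in G_n$, $h\in G_k$. There are between $1$ and $m_0$ of these. Take $q$-th powers and sum.

(c) By (b), the sequence $m_0^qZ_n(\chi)$, $n\ge R$, is submultiplicative. This gives the dichotomy. Exponential decay of $Z_n(1)$ would give $P(q,t)<\infty$ for some $t>T(q)$, which is impossible. ∎

## 3. A regeneration word

Define
$$N(g)=\{h\in G:\ gG\cap hG\ne\emptyset,\ \ |L(kg)-L(kh)|\le4c\text{ for all }k\in G\}.$$
Every word $U$ representing an element of $gG$ has a prefix representing an element of $N(g)$. Indeed, $L(U)\ge L(g)-c$, so (2) with $r=\min\{L(g),L(U)\}$ gives a prefix whose $L$-value is within $2c$ of $L(g)$.

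We have $kN(g)\subset N(kg)$, and $\#N(g)$ is bounded by (H2). Choose a word $a$ maximising $\#N(a)$, and put $N=N(a)$. By cancellation and maximality,
$$N(ga)=gN\qquad\text{for all }g\in G.$$

### Matrix products

For $f\in N$, let $\mathcal E_f$ be the set of words $J$ such that $fS_{J'}\notin N$ for every nonempty prefix $J'$ of $J$. Put
$$E_f=\{fS_J:J\in\mathcal E_f\},\qquad V_f(y)=\sum_{J\in\mathcal E_f,\ fS_J=y}p_J .$$

Cut a word representing $gah$ after its longest prefix with image in $gN$. By cancellation, this gives a bijection from the words representing $gah$ to the triples $(f,I,J)$ with
$$f\in N,\qquad S_I=gf,\qquad J\in\mathcal E_f,\qquad fS_J=ah.\tag{3}$$
Hence $W(gah)=\sum_fW(gf)V_f(ah)$.

Introduce a row vector, a column vector and a matrix, indexed by $N$:
$$u(g)=(W(gf))_f,\qquad v(h)=(V_f(ah))_f,\qquad M(h)=(V_f(ahf'))_{f,f'}.$$
Then $W(gah)=u(g)v(h)$ and $u(gah)=u(g)M(h)$. By induction,
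$$W(g\,ah_1\,ah_2\cdots ah_k)=u(g)M(h_1)\cdots M(h_{k-1})v(h_k).\tag{4}$$

**Lemma 2.** *There are a nonempty word $b$ and a nonempty set $N_+\subset N$ with the following properties.*

- *If $f\notin N_+$, then $abG\cap E_f=\emptyset$.*
- *If $f\in N_+$, then $ab=fS_J$ for a word $J$ such that $JU\in\mathcal E_f$ for every word $U$.*

*In particular, the rows of $B=M(b)$ indexed by $N_+$ are strictly positive, and its other rows vanish.*

*Proof.* Suppose $J\in\mathcal E_f$ and $L(fS_J)>c+\max_NL$. Then no element of $fS_JG$ lies in $N$, so $JU\in\mathcal E_f$ for all $U$.

Start with a nonempty $b$ such that $L(ab)>2c+\max_NL$. Then all elements of $abG$ have $L>c+\max_NL$. Go through the elements $f\in N$ in turn. If $abG$ meets $E_f$, extend $b$ so that $ab\in E_f$, and put $f$ in $N_+$. Otherwise do nothing.

Both stated properties persist under further extensions of $b$. The set $N_+$ is nonempty because $0<W(ab)=\sum_fW(f)V_f(ab)$. ∎

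Let $\ell=|aba|$, $w_-=1^\ell$ and $w_+=2^\ell$, and define
$$w=w_-\,aba\,w_+ .$$
Distinct occurrences of $w$ in a word cannot overlap. Indeed, a nonempty proper prefix of $w$ that is also a suffix must begin with $1^\ell$ and end with $2^\ell$. It would give $w$ a period at most $\ell$, forcing all letters of $w$ to be $1$.

Write $|\cdot|$ for the $\ell^1$ norm. Let $\beta$ be the largest ratio of two positive entries of $B$. Let $\Delta$ be the set of probability vectors $\xi$ supported on $N_+$ with $\xi_f\le\beta\xi_{f'}$ for all $f,f'\in N_+$. The $N_+$-coordinates of such vectors are at least $1/(\beta\#N)$. The matrix $B$ maps every nonzero nonnegative vector to a positive multiple of an element of $\Delta$.

For a word $I$ put $A_I=B\,M(w_+Iw_-)$.

**Lemma 3.** *For $\xi\in\Delta$ we have $A_I\xi\ne0$ and $A_I\xi/|A_I\xi|\in\Delta$. Uniformly in $k\ge0$, $g,h\in G$, words $I_1,\dots,I_k$ and $\xi\in\Delta$,*
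$$W(g\,wI_1\cdots wI_k\,wh)\asymp W(gw)\,|A_{I_1}\cdots A_{I_k}\xi|\,W(wh).\tag{5}$$

*Proof.* By (4), the left side of (5) equals
$$u(gw_-)A_{I_1}\cdots A_{I_k}Bv(w_+h).$$
All vectors in $\Delta$ are comparable coordinatewise, so $W(wIw)>0$ implies $A_I\xi\ne0$. The first assertion follows.

The displayed product is thus comparable to
$$\Big(\sum_{f\in N_+}u(gw_-)_f\Big)\,|A_{I_1}\cdots A_{I_k}\xi|\,|Bv(w_+h)|.$$
Take $k=0$ and let $h$, respectively $g$, be the identity. This shows that the outer factors are comparable to $W(gw)$ and $W(wh)$. ∎

## 4. Words with few occurrences of $w$

Let $\operatorname{occ}(I)$ be the number of occurrences of $w$ in $I$. Let $\Omega\subset\mathbb R^2$ be the interior of the set of $(q,t)$ for which
$$\sum_{\operatorname{occ}(I)\le2}\varphi_{q,t}(I)<\infty.$$

**Proposition 4.** *For every $q\ge0$, the point $(q,T(q))$ lies in $\Omega$.*

*Proof.* Put $\hat w=abwa$. Let $\kappa(g)$ be the largest number of disjoint occurrences of $\hat w$ in a word representing $g$. Then $\kappa(gh)\ge\kappa(g)+\kappa(h)$.

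**Step 1.** *There is $\theta\in(0,1)$ such that*
$$\widetilde W(g):=\sum_{S_I=g}p_I2^{-\operatorname{occ}(I)}\le\theta^{\kappa(g)}W(g).$$

Define $\tilde u,\tilde v,\widetilde M$ like $u,v,M$, with $p_J$ replaced by $p_J2^{-\operatorname{occ}(J)}$. They are entrywise at most $u,v,M$. Since $\operatorname{occ}(IJ)\ge\operatorname{occ}(I)+\operatorname{occ}(J)$, the bijection (3) gives (4) for the modified quantities, with $\le$ in place of equality.

The rows of $M(bw)$ outside $N_+$ vanish. Let $f\in N_+$ and $f'=S_U\in N$, and take $J$ from Lemma 2. The word $JwU$ contributes to the entry $M(bw)_{f,f'}$, and it contains $w$. So $\widetilde M(bw)\le\theta M(bw)$ entrywise for some $\theta\in(0,1)$.

If $\kappa(g)=k\ge1$, write $g=g_0\,a(bw)\,ag_1\cdots a(bw)\,ag_k$. The corresponding product (4) contains $k$ factors $M(bw)$. This proves Step 1.

**Step 2.** *There is $C_0$ such that if $g\,ab\hat w\,h=g'ab\hat w\,h'$ and $L(g')\ge L(g)+C_0$, then $\kappa(h)\ge1$.*

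Represent the common element by a word $I\,ab\hat w\,J$ with $S_I=g$ and $S_J=h$. Apply (3) to this word, using the factorisation $g'a(b\hat wh')$. We obtain a prefix representing $g'f$, where $f\in N$ and $ab\hat wh'\in E_f$. By Lemma 2, $f\in N_+$ and $ab=fy$ for some $y\in G$.

This prefix has $L\ge L(g')-c$. Every prefix of $Iab\hat w$ has $L\le L(g)+O(1)$. So for large $C_0$ the prefix has the form $Iab\hat wJ'$. Then
$$g\,ab\hat w\,h=g'f\,y\hat wh'=g\,ab\hat w\,S_{J'}\,y\hat wh'.$$
Cancelling gives $h=S_{J'}y\hat wh'$, as required.

**Step 3.** *Let $\chi_k$ be the indicator of $\{\kappa<2^k\}$. Then $\liminf_nZ_n(\chi_k)=0$ for all $k\ge0$.*

The function $\chi_0$ is submultiplicative. If the claim failed for $k=0$, Lemma 1(c) would give $Z_j(\chi_0)\ge m_0^{-q}$ for all $j\ge R$. For large $n$, consider the triples $(j,g,h)$ with
$$R\le j\le n-R,\qquad g\in G_j,\qquad h\in G_{n-j},\qquad\kappa(g)=\kappa(h)=0.$$

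The map $(j,g,h)\mapsto g\,ab\hat w\,h$ has bounded multiplicity. Indeed, by Step 2 the product determines $L(g)$ up to $C_0$. So (H2) leaves boundedly many choices for $g$ and $j$, and then $h$ is determined by cancellation.

All these products have $L=n+O(1)$. Lemma 1(a) and the supermultiplicativity of $W$ now give
$$1\gtrsim\sum_{j=R}^{n-R}Z_j(\chi_0)Z_{n-j}(\chi_0)\ge(n-2R)\,m_0^{-2q},$$
which is false for large $n$.

For the induction on $k$, note that $\chi_{k+1}(gh)\le\chi_k(g)+\chi_k(h)$. By Lemma 1(a) and (b), $Z_{2n}(\chi_{k+1})\lesssim Z_n(\chi_k)$.

**Step 4.** Since $\theta^\kappa\le\theta^{2^k}+\chi_k$ for every $k$, Step 3 and Lemma 1(a) give $\liminf Z_n(\theta^\kappa)=0$. The function $\theta^\kappa$ is submultiplicative, so $Z_n(\theta^\kappa)$ decays exponentially. By Step 1, for some $t>T(q)$,
$$\sum_{\operatorname{occ}(I)\le2}\varphi_{q,t}(I)\le4\sum_g\widetilde W(g)W(g)^{q-1}e^{tL(g)}\le4\sum_g\theta^{\kappa(g)}W(g)^qe^{tL(g)}<\infty .$$
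Finally, $|\log W(I)|\le|\log p_I|\lesssim1+L(I)$. Hence $\varphi_{q',t'}\lesssim\varphi_{q,t}$ for all $(q',t')$ in a neighbourhood of $(q,T(q))$ in $\mathbb R^2$. ∎

## 5. Proof of Theorem C

We use a standard form of the Ruelle–Perron–Frobenius theorem, and include its proof.

**Lemma 5.** *Let $Y$ be a compact metric space. Let $F_I:Y\to Y$ be countably many maps with Lipschitz constants at most $\gamma<1$. Let $\rho_I:Y\to(0,\infty)$ have uniformly Lipschitz logarithms, with $\sum_I\sup\rho_I<\infty$. Define*
$$\mathcal Lf=\sum_I\rho_I\cdot f\circ F_I$$
*on $\operatorname{Lip}(Y)$. Then $\mathcal L$ has an algebraically simple eigenvalue $\Lambda>0$ with a strictly positive eigenfunction, and the rest of its spectrum lies in a disc of smaller radius. Also $\mathcal L^k1\asymp\Lambda^k$.*

*Proof.* The Schauder–Tychonoff theorem gives a probability measure $\nu$ and $\Lambda>0$ with $\mathcal L^*\nu=\Lambda\nu$. By contraction, the logarithms of the weights in $\mathcal L^k$ are Lipschitz uniformly in $k$. The functions $\Lambda^{-k}\mathcal L^k1$ have $\nu$-integral $1$, so they are $\asymp1$ and uniformly Lipschitz. A limit point of their Cesàro averages is a positive Lipschitz eigenfunction $H$.

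Put $Qf=\mathcal L(Hf)/(\Lambda H)$. Then $Q^kf=\sum_{\mathbf I}\pi_{\mathbf I}\cdot f\circ F_{\mathbf I}$, summed over $k$-tuples $\mathbf I$. Here $\sum\pi_{\mathbf I}=1$, and the functions $\log\pi_{\mathbf I}$ are Lipschitz uniformly in $k$ and $\mathbf I$. In particular, $\pi_{\mathbf I}(z)\ge\eta\,\pi_{\mathbf I}(z')$ for a fixed $\eta>0$. For real $f$ this gives
$$\operatorname{Lip}Q^kf\le\gamma^k\operatorname{Lip}f+C\operatorname{osc}f,$$
$$\operatorname{osc}Q^kf\le(1-\eta)\operatorname{osc}f+\gamma^k\operatorname{diam}(Y)\operatorname{Lip}f.$$
For large $k$, the operator $Q^k$ therefore contracts the seminorm $\operatorname{osc}+\frac{\eta}{2C}\operatorname{Lip}$ by the factor $1-\eta/2$. Thus $Q1=1$, and $Q$ has spectral radius less than $1$ modulo constants. ∎

### The induced operator

Let $\mathcal I$ be the set of words not containing $w$, including the empty word. Give $\Delta$ the Hilbert metric
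$$d(\xi,\xi')=\log\max_{f,f'\in N_+}\frac{\xi_f\,\xi'_{f'}}{\xi_{f'}\,\xi'_f}.$$
Give $\Sigma$ a standard metric for which $\psi$ is Lipschitz, and give $Y=\Delta\times\Sigma$ the sum metric. For $I\in\mathcal I$ and $z=(\xi,\omega)$ put
$$F_I(z)=\Big(\frac{A_I\xi}{|A_I\xi|},\ wI\omega\Big),\qquad \rho_I(z)=p_{wI}\,|A_I\xi|^{q-1}e^{t\psi_{wI}(\omega)}.$$

Each $A_I$ maps the open positive cone of $\mathbb R^{N_+}$ into the cone over $\Delta$, which has Hilbert diameter at most $2\log\beta$. By Birkhoff's theorem [Bi], $A_I$ contracts $d$ by the factor $\tanh(\frac12\log\beta)<1$. So the maps $F_I$ are uniform contractions.

The functions $\log|A_I\xi|$ are $1$-Lipschitz, since $e^{-d(\xi,\xi')}\xi'\le\xi\le e^{d(\xi,\xi')}\xi'$. The functions $\psi_{wI}$ are uniformly Lipschitz. By (5) and (H1), $\rho_I\asymp\varphi_{q,t}(wIw)$, and $\operatorname{occ}(wIw)=2$. Thus Lemma 5 applies whenever $(q,t)\in\Omega$. Write $\mathcal L_{q,t}$ and $\Lambda(q,t)$ for the operator and its leading eigenvalue.

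Each summand of $\mathcal L_{q,t}$ is an entire operator-valued function of $(q,t)\in\mathbb C^2$. Its norm is $\lesssim\varphi_{\operatorname{Re}q,\operatorname{Re}t}(wIw)$, locally uniformly. On a closed rectangle in $\Omega$, this bound is at most the sum of its values at the four corners. Hence $\mathcal L_{q,t}$ is holomorphic near $\Omega$.

A simple isolated eigenvalue of a holomorphic family of operators varies holomorphically [K, Ch. VII], and the spectral gap persists under small perturbations. So $\Lambda$ is real analytic on $\Omega$. Since $\psi_{wI}\ge\min\psi$, we also have
$$\partial_t\log\Lambda\ge\min\psi>0.\tag{6}$$

### Analyticity

By (5) and (H1), uniformly in $k\ge0$, $z\in Y$ and arbitrary words $J,J'$,
$$\sum_{I_1,\dots,I_k\in\mathcal I}\varphi_{q,t}(J\,wI_1\cdots wI_k\,wJ')\asymp\varphi_{q,t}(Jw)\;\mathcal L_{q,t}^k1(z)\;\varphi_{q,t}(wJ').\tag{7}$$
Occurrences of $w$ do not overlap. So every word containing $w$ has exactly one expression of this form with $J,J'\in\mathcal I$. On $\Omega$, the sums of $\varphi_{q,t}(J)$, $\varphi_{q,t}(Jw)$ and $\varphi_{q,t}(wJ)$ over $J\in\mathcal I$ are finite. Summing (7) gives
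$$P(q,t)<\infty\iff\Lambda(q,t)<1\qquad\text{for }(q,t)\in\Omega.\tag{8}$$

Let $q_*\ge0$. Proposition 4, (8) and continuity give $\Lambda(q_*,T(q_*))=1$. By (6) and the implicit function theorem, the equation $\Lambda(q,t)=1$ has an analytic solution $t(q)$ near $q_*$. By (6) and (8), $t(q)=T(q)$.

This applies in particular at $q_*=0$. So there is $q_0<0$ such that $T$ is analytic on $(q_0,\infty)$ and
$$(q,T(q))\in\Omega,\qquad\Lambda(q,T(q))=1\qquad(q>q_0).\tag{9}$$

### The second derivative

Suppose $T''(q_*)=0$ for some $q_*>q_0$. By (9),
$$\Lambda_r:=\Lambda\big(q_*+r,\ T(q_*)+rT'(q_*)\big)=1+O(r^3).$$
Conjugate the corresponding operators by the positive eigenfunction at $r=0$. They become
$$Q_rf=\sum_I\pi_Ie^{r\Psi_I}f\circ F_I,\qquad\Psi_I=\log|A_I\xi|+T'(q_*)\psi_{wI}(\omega),$$
with $\pi_I>0$ and $\sum\pi_I=1$. Let $\nu$ be a stationary probability measure for $Q_0$. Its support is mapped into itself by each $F_I$.

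Let $H_r=1+rh_1+\frac12r^2h_2+\cdots$ be the leading eigenfunction of $Q_r$, normalised by $\int H_r\,d\nu=1$. Compare coefficients in $Q_rH_r=\Lambda_rH_r$, and integrate the second-order identity against $\nu$. This gives
$$\sum_I\pi_I(\Psi_I+h_1\circ F_I)=h_1,\qquad\int\sum_I\pi_I\big(\Psi_I^2+2\Psi_I\,h_1\circ F_I\big)\,d\nu=0.$$
Together with stationarity, these identities yield
$$\int\sum_I\pi_I(\Psi_I+h_1\circ F_I-h_1)^2\,d\nu=\int\big(Q_0(h_1^2)-h_1^2\big)\,d\nu=0.$$

So $\Psi_I=h_1-h_1\circ F_I$ on $\operatorname{supp}\nu$. By telescoping, $Q_r^k1\asymp1$ there, uniformly in $k$. Hence $\Lambda_r=1$ for small real $r$. Thus $T$ is affine near $q_*$, and by analyticity on all of $(q_0,\infty)$. Since $T$ is concave, Theorem C follows. ∎

## 6. Proof of Theorem A

Take $L(g)=-\log\operatorname{diam}gK$. By (1), $G$ is left-cancellative and (H1) holds. If $gG\cap hG\ne\emptyset$, then $gK\cap hK\ne\emptyset$, so the WSC gives (H2). We show that $\tau=T$ on $(q_0,\infty)$.

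Put $\delta_n=e^{R-n}$, so that $\operatorname{diam}gK\le\delta_n$ for $g\in G_n$. For $g\in G$ and Borel sets $E$,
$$\mu(gK)\ge W(g),\qquad\mu(E)\le\sum_{h\in G_n,\ hK\cap E\ne\emptyset}W(h).\tag{10}$$
The first inequality holds because the words representing $g$ define disjoint cylinders in $\Sigma$. The second holds because, by (2), every infinite word has a prefix with image in $G_n$.

Let $\delta\in[\delta_n,e\delta_n]$ and choose $x_g\in gK$ for each $g\in G_n$. By the WSC, each ball $B(x_g,\delta)$ meets boundedly many of the others. So these balls split into boundedly many disjoint families. For every real $q$ we get
$$\sum_{g\in G_n}\mu(B(x_g,\delta))^q\lesssim\Theta(q,\delta).\tag{11}$$

**The case $q\ge0$.** A $\delta$-ball meets $gK$ for boundedly many $g\in G_n$. Each such $gK$ meets boundedly many balls of a disjoint family of $\delta$-balls. So (10), (11) and Lemma 1(c) give
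$$\Theta(q,\delta)\asymp\sum_{g\in G_n}W(g)^q\asymp\delta^{T(q)}.$$

**The case $q_0<q<0$.** Each $\delta$-ball centred in $K$ contains a set $gK$ with $g\in G_n$, and disjoint balls give distinct elements $g$. By (10), for every $t<T(q)$,
$$\Theta(q,\delta)\le\sum_{g\in G_n}W(g)^q\lesssim\delta^t.$$
Thus $\tau(q)\ge T(q)$.

For the reverse inequality we use a second maximal neighbourhood. Let $N'(g)$ be the set of $h\in G$ such that, for all $k\in G$,
$$|L(kg)-L(kh)|\le C_1,\qquad\operatorname{dist}(kgK,khK)\le C_1\operatorname{diam}kgK.$$
By (1), we can fix $C_1$ so that $h\in N'(g)$ whenever $g,h\in G_n$ and $\operatorname{dist}(gK,hK)\le\delta_n$ for some $n$.

We have $kN'(g)\subset N'(kg)$, and $\#N'(g)$ is bounded by the WSC. So a word $a'$ maximising $\#N'(a')$ satisfies $N'(ga')=gN'(a')$ for all $g$. If $y=gwa'\in G_n$ and $x\in yK$, then (10) and (5) give
$$\mu(B(x,\delta_n))\le\sum_{f\in N'(a')}W(gwf)\asymp W(gw)\asymp W(y).\tag{12}$$

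Since $q<0$, combining (11), (12), (7) and (9) gives
$$\begin{aligned}
\sum_n\Theta(q,\delta_n)e^{nT(q)}&\gtrsim\sum_{y\in Gwa'}W(y)^qe^{T(q)L(y)}\\
&\ge\sum_{k\ge0}\ \sum_{I_1,\dots,I_k\in\mathcal I}\varphi_{q,T(q)}(wI_1\cdots wI_k\,wa')\\
&\gtrsim\sum_{k\ge0}\Lambda(q,T(q))^k=\infty .
\end{aligned}$$
If $\tau(q)>T(q)$, the series on the left would converge. So $\tau(q)=T(q)$, and part 1 follows from Theorem C.

**Part 2.** Suppose $\mu(B(x,\delta))\lesssim\delta^s$. Then $\tau(q)\ge s(q-1)$ for $q\ge1$. Concavity, with $\tau(0)=-s$ and $\tau(1)=0$, gives the reverse inequality there. By analyticity, $\tau(q)=s(q-1)$ on $(q_0,\infty)$.

Conversely, suppose $\tau''$ vanishes somewhere on $(q_0,\infty)$. Then $T(q)=s(q-1)$ there, by Theorem C. Take $q$-th roots in Lemma 1(a) and let $q\to\infty$. This gives $W(g)\le e^{(R+c-n)s}$ for $g\in G_n$. By (10) and the WSC, $\mu(B(x,\delta))\lesssim\delta^s$. ∎

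## 7. Proof of Theorem B

Let $K$ be the attractor and $G$ the monoid of the affine maps $S_I$. Put $L(S_I)=|I|\log(1/\lambda)$ and $\Gamma_n=\{S_I:|I|=n\}$. Then (H1) holds with $\psi$ constant.

**Condition (H2).** This is a Garsia-type argument; compare [AFKP, BF]. Suppose $g,h\in\Gamma_n$ and $gg'=hh'$ with $g',h'\in G$. Put
$$x=\lambda^{-n}(g(0)-h(0))=h'(0)-g'(0).$$
Then $x$ has two expressions as a finite sum,
$$x=\sum_{j\ge1}d_j\lambda^{-j}=\sum_{j\ge0}d'_j\lambda^j,$$
with coefficients in $D=\{t_i-t_j\}$.

Let $v$ be a place of the number field $\mathbb Q(\lambda,t_1,\dots,t_m)$. Use the first expression if $|\lambda|_v\ge1$, and the second otherwise. At finite places this gives $|x|_v\le\max_{d\in D}|d|_v$, so $x$ lies in a fixed fractional ideal. At infinite places $|\lambda|_v\ne1$, so a geometric series bounds $|x|_v$.

Hence $x$ lies in a fixed finite set. Since $g$ and $x$ determine $h$, there are boundedly many $h$ for each $g$. If the lengths of $g$ and $h$ differ by a bounded amount, truncate a word for the longer one to reduce to the case of equal lengths. This proves (H2).

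By Theorem C, $T$ is analytic on a neighbourhood of $[0,\infty)$. The proof of Lemma 1 applies with $\Gamma_n$ in place of the layers, and gives
$$\sum_{g\in\Gamma_n}W(g)^q\asymp\lambda^{nT(q)}\qquad(q\ge0).$$

**The range $q\ge1$.** We use Shmerkin's theorem [Sh], in the form stated in [BF, Theorem 3.1(ii)]. For every IFS on $\mathbb R$ with a common algebraic ratio $\lambda$ and algebraic translations,
$$\tau(q)=\min\Big\{q-1,\ \lim_{n\to\infty}\frac{\log\sum_{g\in\Gamma_n}W(g)^q}{n\log\lambda}\Big\}\qquad(q\ge1).\tag{13}$$
So in our case $\tau(q)=\min\{q-1,T(q)\}$ for $q\ge1$.

**The range $0<q\le1$.** We extend the formula of [BF, Theorem 1.2] to systems with exact overlaps. We have $\tau(0)\ge-1$. Also $\tau\ge T$ on $(0,1]$. Indeed, for a ball $E$ of radius comparable to $\lambda^n$,
$$\mu(E)^q\le\sum_{g\in\Gamma_n,\ gK\cap E\ne\emptyset}W(g)^q,$$
and each $gK$ meets boundedly many disjoint balls of that radius.

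Put $\Phi(r)=rT'(r)-T(r)$, which is continuous and nonincreasing on $[0,\infty)$. We claim that
$$\tau(q)\le qT'(r)-\min\{1,\Phi(r)\}\qquad(q,r>0).\tag{14}$$

To prove this, let $\alpha=T'(r)$, fix $\varepsilon>0$, and set
$$H_n=\{g\in\Gamma_n:\ \lambda^{n(\alpha+\varepsilon)}\le W(g)\le\lambda^{n(\alpha-\varepsilon)}\}.$$
For small $\eta>0$,
$$\sum_{g\in\Gamma_n\setminus H_n}W(g)^r\lesssim\lambda^{n(T(r+\eta)-\eta(\alpha-\varepsilon))}+\lambda^{n(T(r-\eta)+\eta(\alpha+\varepsilon))}=o(\lambda^{nT(r)}).$$
Therefore $\#H_n\gtrsim\lambda^{-n(\Phi(r)-r\varepsilon)}$.

Let $\nu$ be the self-similar measure of the IFS $H_n$ with equal weights. A map has at most $m_0^k$ factorisations into $k$ elements of $H_n$. So the squared probabilities of the distinct $k$-fold products sum to at most $(m_0/\#H_n)^k$. Apply (13) to $\nu$ with exponent $2$. For a fixed large $n$ this gives
$$\tau_\nu(2)\ge\min\{1,\Phi(r)-2r\varepsilon\}.$$
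By Cauchy–Schwarz, the same number bounds the lower box dimension of $\operatorname{supp}\nu\subset K$ from below.

Every $x\in\operatorname{supp}\nu$ lies in $gK$ for some product $g$ of $k$ elements of $H_n$. Hence
$$\mu\big(B(x,\lambda^{nk}\operatorname{diam}K)\big)\ge W(g)\ge\lambda^{nk(\alpha+\varepsilon)}.$$
Packing $\operatorname{supp}\nu$ with these balls and letting $k\to\infty$ gives
$$\tau(q)\le q(\alpha+\varepsilon)-\min\{1,\Phi(r)-2r\varepsilon\}.$$
Letting $\varepsilon\to0$ proves (14).

**Conclusion.** There are two cases.

*Case $T'(1)<1$.* Let $q_1=\min\{r\in[0,1]:\Phi(r)\le1\}$. For $q\ge1$, concavity gives $T(q)\le q-1$, so $\tau(q)=T(q)$. For positive $q\in[q_1,1]$, (14) with $r=q$ gives $\tau(q)\le T(q)$, and so again $\tau(q)=T(q)$.

If $q_1>0$, then $\Phi(q_1)=1$, and (14) gives $\tau(q)\le qT'(q_1)-1$. Equality holds at $q_1$, and $\tau(0)\ge-1$. By concavity, equality holds on all of $(0,q_1]$.

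*Case $T'(1)\ge1$.* By (13), the right derivative of $\tau$ at $1$ equals $1$. Concavity and $\tau(0)\ge-1$ then give $\tau(q)=q-1$ on $(0,1]$. Put $q_1=\sup\{q\ge1:T(q)\ge q-1\}$. By (13) and the concavity of $T$, we have $\tau(q)=q-1$ on $(0,q_1)$ and $\tau=T$ on $(q_1,\infty)$.

In both cases $\tau$ is affine on $(0,q_1)$ and equals the analytic function $T$ on $(q_1,\infty)$. ∎
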